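\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defth}[theorem]{Definition-Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathbf b}
\newcommand{\vv}{\mathrm v}
\newcommand{\kk}{\mathsf k}
\newcommand{\nn}{\mathsf n}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}

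\title{The exact range of the quantum Mabuchi path integral\\ in an arbitrary K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lacoin, Rhodes and Vargas constructed the path integral for the Liouville action plus $\beta$ times the Mabuchi K-energy on hyperbolic surfaces, for $\gamma<1$ and $\beta\ge0$. We determine, up to two endpoints, the set of real $\beta$ for which this path integral converges. The result holds for every compact K\"ahler manifold, every K\"ahler class and every subcritical $\gamma$, with no stability assumption. The two critical couplings are those of explicit finite-dimensional integrals of the classical K-energy over configurations of small balls. On the blow-up of $\mathbb{CP}^2$ at a point the upper critical coupling is finite, and we compute it. There are also Fano manifolds whose K-energy is unbounded below and whose upper critical coupling is infinite. The proof shows that the large deviations of the quantum K-energy are produced by finitely many bubbles of Gaussian multiplicative chaos, and finds the exact cost of these bubbles.
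\end{abstract}

{\footnotesize
\noindent{\bf Key words or phrases:} Mabuchi K-energy, Gaussian multiplicative chaos, random K\"ahler metrics, large deviations.

\noindent{\bf MSC subject classifications:} 60G57, 81T20, 32Q15, 32W20.}

\tableofcontents

\section{Introduction and motivations}

This paper asks when the Mabuchi K-energy can serve as the action of a random K\"ahler metric. In two-dimensional quantum gravity the K-energy appears next to the Liouville action once the matter is slightly massive \cite{FKZ,BFK}. This leads to the formal measure
\begin{equation}\label{formal}
e^{-\beta\cS_{\rm M}(\varphi,g)-\cS_{\rm L}(\varphi,g)}\,\mathcal D\varphi ,
\end{equation}
where $\cS_{\rm L}$ and $\cS_{\rm M}$ are the renormalized Liouville and Mabuchi actions of the volume form $e^{\gamma\varphi}\vv_g$.

Lacoin, Rhodes and Vargas \cite{LRV} gave a meaning to \eqref{formal} on surfaces of genus $\mathbf h\ge2$, using Gaussian multiplicative chaos (GMC) and its derivative in $\gamma$. They proved that the total mass is finite if
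\[
\gamma<1,\qquad 0<\beta<\tfrac{\mathbf h-1}{2}\big(\tfrac4{\gamma^2}-\tfrac{\gamma^2}4\big),
\]
and that the Weyl anomaly contains the classical K-energy. Their construction is confined to complex dimension one.

Several of its ingredients have since been developed. The derivative of GMC exists in the whole subcritical phase \cite{JSW,Lac,Jego}. Its left tail has been studied for branching models \cite{BV,CHM}, and small deviations of GMC were sharpened in \cite{BOW}. Liouville theory alone has been extended to even-dimensional manifolds \cite{Cer,DHKS}.

In complex dimension $n\ge2$ the Calabi--Yau theorem turns a volume form into a K\"ahler metric of a prescribed class, so \eqref{formal} still makes formal sense. But the K-energy of a class may now be unbounded below. One could expect that such an instability makes \eqref{formal} diverge for large $\beta$, or on the contrary that the Liouville action always prevents divergence. Both expectations are wrong. Our main result, Definition-Theorem \ref{main}, gives the correct criterion.

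To describe it, let $d=2n$, $\gamma\in(0,\sqrt{2d})$ and $Q=\frac d\gamma+\frac\gamma2$. To $N$ balls $\bb=(b_1,\dots,b_N)$ and a probability vector $z$ we attach the measure $\nu_{\bb,z}$ which spreads the mass $z_i$ uniformly on $b_i$. With $\cK$ the \emph{classical} K-energy, set
\begin{equation}\label{ZN}
Z_N(\beta)=\int e^{-\cA(\bb)}\max_z e^{-2\beta\cK(\nu_{\bb,z})}\,d\bb .
\end{equation}
Here $d\bb$ is the scale invariant measure on balls. The cost $\cA(\bb)$ is $Q^2/2$ times the length of the tree of scales spanned by the balls, with a correction when the total curvature is large (see Section \ref{sec:bubbles}). Let $\beta_-<0<\beta_+$ be the endpoints of the interval on which all the $Z_N$ are finite. We prove that
\begin{center}
\emph{at fixed volume, \eqref{formal} has finite mass for $\beta\in(\beta_-,\beta_+)$ and infinite mass for $\beta\notin[\beta_-,\beta_+]$.}
\end{center}
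We also obtain the Weyl anomaly and the law of the volume.

Thus the path integral only sees the instabilities that come from concentrating the volume near finitely many points. On the blow-up of $\mathbb{CP}^2$ at one point, in the anticanonical class, these give $\beta_+=\frac8{\gamma^2}+\frac{\gamma^2}8$ when the total curvature is at most $1$. The product of this surface with a del Pezzo surface of degree one is still unstable, yet it has $\beta_+=\infty$. In the setting of \cite{LRV}, the total mass is finite for all $\gamma\in(0,2)$ and
\[
-\tfrac1{8\mathbf h}\big(\tfrac2\gamma-\tfrac\gamma2\big)^2<\beta<\tfrac{\mathbf h-1}{2}\big(\tfrac4{\gamma^2}-\tfrac{\gamma^2}4\big),
\]
and neither bound can be moved.

The proof has three ingredients.
\begin{itemize}
\item[(1)] \emph{Two local estimates.} In each cube, the renormalized entropy of GMC and its distance to the uniform measure, tested against plurisubharmonic functions, have exponential tails. The second estimate also produces the K\"ahler potential, through a criterion of Dinh and Nguy\^en \cite{DN}. For large $\gamma$ the dimension of GMC is below $2n-2$, so conditions on the mass of balls such as that of \cite{Hiep} do not apply.
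\item[(2)] \emph{A reduction to bubbles.} Outside an event of probability $e^{-LT}$, the quantum K-energy is within $\delta T$ of the classical K-energy of a bounded number of balls. Such mixtures are familiar test configurations in conformal geometry \cite{BC,DM}.
\item[(3)] \emph{Matching bounds} on the weight of a given configuration, which is $e^{-\cA(\bb)+o(T)}$.
\end{itemize}

We do not decide what happens at $\beta=\beta_\pm$. The critical value $\gamma=\sqrt{2d}$ and conical singularities are not treated.

\subsection*{Organization of the paper}
Section \ref{sec:back} introduces the classical functionals and the numbers $\beta_\pm$. Section \ref{sec:def} states the main result and reduces it to an integrability statement, Theorem \ref{th:int}. Section \ref{sec:int} derives that theorem from the two local estimates, which are proved in Sections \ref{sec:ent} and \ref{sec:psh}. The appendices contain the decomposition of the field, a continuity estimate for the energy, and the examples.

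\section{Background and notations}\label{sec:back}

\subsection{Conventions}
Throughout, $M$ is a compact connected K\"ahler manifold of complex dimension $n$, with K\"ahler form $\omega_0$ and Riemannian metric $g_0$. We fix
\[
d=2n,\qquad \gamma\in(0,\sqrt{2d}),\qquad Q=\tfrac d\gamma+\tfrac\gamma2,\qquad\theta=1-\tfrac{\gamma^2}{2d}.
\]
We write $|x-y|$ and $b(x,r)$ for the distance and the balls of $g_0$. A conformal metric $g=e^wg_0$ has volume measure $\vv_g$ and volume $V_g$, and $\sigma_g=\vv_g/V_g$. The index $g$ is dropped when $g=g_0$. For a measure $\nu$ and a set $B$, $\nu_B$ is the restriction of $\nu$ to $B$, normalized to mass one. Constants $C,c>0$ depend only on the fixed data, unless an index says otherwise.

\subsection{The classical K-energy}
We refer to \cite{GZ} for pluripotential theory. Let $dd^c=\frac i{2\pi}\partial\bar\partial$, $\mathsf V=\int\omega_0^n$, and $\omega_\phi=\omega+dd^c\phi$ for a K\"ahler form $\omega\in[\omega_0]$. A bounded $\omega$-plurisubharmonic ($\omega$-psh) function $\phi$ is a \emph{potential} of a probability measure $\nu$ if $\omega_\phi^n=\mathsf V\nu$. It is unique up to a constant.

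\begin{theorem}[{\cite[Theorem 1.1]{DN}}]\label{th:DN}
A probability measure $\nu$ has a H\"older continuous potential if and only if $u\mapsto\int u\,d\nu$ is H\"older continuous, for the $L^1(\sigma)$ distance, on the set of $\omega_0$-psh functions with $\int u\,d\sigma=0$.
\end{theorem}

By Yau's theorem, each $g=e^wg_0$ determines a unique K\"ahler form $\omega\in[\omega_0]$ with $\omega^n=\mathsf V\sigma_g$. As in \cite{Ber,BJ} we regard the K-energy based at this form as a function of the measure. The Chen--Tian formula \cite{Chen} reads $\cK_g(\nu)=\Ent(\nu|\sigma_g)+\cJ_g(\nu)$, where $\Ent$ is relative entropy and
\[
\cJ_g(\nu)=\frac1{\mathsf V}\int_M\phi\,\Big(\frac{\bar S}{n+1}\sum_{j=0}^n\omega_\phi^j\wedge\omega^{n-j}-\Ric(\omega)\wedge\sum_{j=0}^{n-1}\omega_\phi^j\wedge\omega^{n-1-j}\Big).
\]
Here $\phi$ is the potential of $\nu$ and $\bar S=n\,c_1(M)\cdot[\omega_0]^{n-1}/\mathsf V$. For $\hat g=e^wg$ we put
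\[
S^{\rm cl}_{\rm M}(\hat g,g)=2\cK_g(\sigma_{\hat g})+2\log(V_{\hat g}/V_g),
\]
which for $n=1$ is the functional used in \cite{LRV}. The cocycle identity $\cK_g(\nu)=\cK_{\hat g}(\nu)+\cK_g(\sigma_{\hat g})$ gives
\begin{equation}\label{cocycle}
\cJ_{\hat g}(\nu)=\cJ_g(\nu)+n\int w\,d\nu-\tfrac12S^{\rm cl}_{\rm M}(\hat g,g).
\end{equation}
This extends from smooth to continuous potentials by uniform approximation.

For probability measures we use the distance
\[
\|\nu-\nu'\|=\sup\Big\{\Big|\int u\,d\nu-\int u\,d\nu'\Big|:\ u\ \text{is $\omega_0$-psh}\Big\}.
\]
We call $\nu$ \emph{$L$-round at $(x,r)$}, where $r\le1$, if it is carried by $b(x,Lr)$ and $\nu\le Lr^{-d}\vv$. Its entropy is then $d\log\frac1r+O_L(1)$. The next lemma is proved in Appendix \ref{app:J} and Section \ref{sec:det}.

\begin{lemma}\label{lem:K}
(i) If $\nu$ and $\nu'$ have bounded potentials, then
\[
|\cJ(\nu)-\cJ(\nu')|\le C\|\nu-\nu'\|^{2^{-n}}\big(1+\|\nu-\sigma\|+\|\nu'-\sigma\|\big)^{1-2^{-n}}.
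\]
(ii) If $\nu$ and $\nu'$ are $L$-round at $(x,r)$ and $(x',r')$, with $r\le r'$ and $|x-x'|\le Lr'$, then $\|\nu-\nu'\|\le C\log(r'/r)+C_L$.
\end{lemma}

\subsection{The Liouville action and the Gaussian field}
Let $P$ be a real, self-adjoint, nonnegative differential operator on $L^2(\vv)$ with the same principal symbol as $(-\Delta)^n$, whose kernel consists of the constants. Let $\kk$ be a smooth signed measure. Put
\[
\cE(f,f')=a_n\int fPf'\,d\vv,\qquad a_n=\frac2{(n-1)!(4\pi)^n},\qquad \kk_{e^wg_0}=\kk+\tfrac12\cE(w,\cdot).
\]
The Liouville action is $\frac12\cE(\varphi,\varphi)+Q\kk_g(\varphi)+\Lambda\int e^{\gamma\varphi}d\vv_g$, with $\Lambda>0$. The \emph{total curvature} $\chi=\kk_g(M)$ does not depend on $g$.

The geometric choice for $P$ is the critical GJMS operator, with $\kk$ equal to $a_n$ times Branson's curvature. It is allowed when the conformal class is admissible in the sense of \cite{DHKS}. For $n=1$ it is the choice of \cite{LRV}, and $\chi=2-2\mathbf h$. The choice $P=(-\Delta)^n$ is available on every manifold. We assume
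\begin{equation}\label{chi}
\gamma Q\chi<2d ,
\end{equation}
which is the condition for Liouville theory itself to exist at fixed volume. It holds if $\chi\le1$, and it implies $\chi<2$. We write $\bar\chi=\max(\chi,1)$.

Let $X$ be the centered Gaussian field with covariance $(a_nP+\Pi)^{-1}$, where $\Pi$ is the projection on constants. The image of $dc\otimes\P$ under $\varphi=c+X$ represents $e^{-\cE(\varphi,\varphi)/2}\mathcal D\varphi$.

\subsection{Bubbles and the critical couplings}\label{sec:bubbles}
A \emph{configuration} is a family $\bb$ of $N$ balls $b_i=b(x_i,r_i)$ with $r_i=e^{-t_i}\le1$. For a probability vector $z$ we set
\[
\nu_{\bb,z}=\sum_iz_i\sigma_{b_i},\qquad d\bb=\prod_ir_i^{-d-1}dr_i\,\vv(dx_i).
\]
Let $d_{ij}=1\wedge\max(r_i,r_j,|x_i-x_j|)$, $\rho_1=1$, and $\rho_i=\min_{j<i}d_{ij}$ for $i\ge2$. The length, the trunk and the cost of $\bb$ are
\[
\ell(\bb)=\sum_i\log\frac{\rho_i}{r_i},\qquad\tau(\bb)=-\log\max_{i,j}d_{ij},\qquad
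\cA(\bb)=\frac{Q^2}2\big(\ell(\bb)-(\bar\chi-1)^2\tau(\bb)\big).
\]
A single ball of radius $e^{-t}$ costs $(d+\kappa)t$, where
\[
\kappa=\tfrac{Q^2}2\big(1-(\bar\chi-1)^2\big)-d .
\]
Condition \eqref{chi} says that $\kappa>0$. For $\chi\le1$ we have $\kappa=\frac12(\frac d\gamma-\frac\gamma2)^2$.

The length has a symmetric description. Call $i$ \emph{active} at scale $\rho<1$ if $r_i<\rho\le\rho_i$, so that $\ell(\bb)$ is the integral of the number of active indices against $d\rho/\rho$. Call $\rho$ \emph{generic} if no distance between centers lies in $[\rho,2\rho)$. The other scales have $d\rho/\rho$-measure $O_N(1)$. At a generic scale,
\begin{equation}\label{active}
\begin{gathered}
|x_i-x_j|<\rho\ \text{ is an equivalence relation on }\{i:r_i<\rho\},\\
\text{and each class contains exactly one active index.}
\end{gathered}
\end{equation}
In particular, reordering the balls changes $\ell$ and $\cA$ by $O_N(1)$.

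\begin{lemma}\label{lem:tree}
For every $i$ and every nonnegative function $f$ of one ball,
\[
\int f(b_i)e^{-\cA(\bb)}d\bb\le C_N\int_0^\infty\!\!\int_Mf\big(b(x,e^{-t})\big)(1+t)^Ne^{-\kappa t}\,\vv(dx)\,dt .
\]
\end{lemma}
\begin{proof}
We may take $i=1$. Since $\tau\le t_1$,
\[
e^{-\cA(\bb)}\le e^{-(d+\kappa)t_1}\prod_{i\ge2}\sum_{j<i}(r_i/d_{ij})^{Q^2/2}.
\]
As $Q^2/2>d$, we have $\int(r_i/d_{ij})^{Q^2/2}(1+t_i)^k\,db_i\le C_k(1+t_j)^{k+1}$. Expand the product and integrate over $b_N,\dots,b_2$ in turn.
\end{proof}

Define $Z_N(\beta)$ by \eqref{ZN}. By H\"older's inequality, the set of $\beta$ such that $Z_N(\beta)<\infty$ for all $N$ is an interval. \emph{We denote its endpoints by $\beta_-$ and $\beta_+$.} Lemma \ref{lem:K} gives $|\cK(\nu_{\bb,z})|\le C(1+\max t_i)$ with $C$ independent of $N$. Hence $\beta_-<0<\beta_+$ by Lemma \ref{lem:tree}.

\section{The path integral and its range of convergence}\label{sec:def}

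We first define the terms of the action. Let $\varphi=X+h$ with $h$ deterministic and continuous. Let $\varphi_{g,\varepsilon}(x)$ be the average of $\varphi$ on the $g$-geodesic sphere of center $x$ and radius $\varepsilon$.

\begin{proposition}\label{prop:def}
(i) For $f$ bounded and measurable, and $\alpha$ in a complex neighborhood of $\gamma$, the limit
\[
\cG^\alpha_g(\varphi;f)=\lim_{\varepsilon\to0}\int f\,\varepsilon^{\alpha^2/2}e^{\alpha\varphi_{g,\varepsilon}}\,d\vv_g
\]
exists in $L^1$, together with its derivatives in $\alpha$. For $h'$ continuous,
\begin{equation}\label{cov}
\cG^\alpha_{e^wg}(\varphi+h';f)=\cG^\alpha_g\big(\varphi;fe^{\alpha h'+(n+\alpha^2/4)w}\big).
\end{equation}
(ii) Almost surely, the normalized GMC measure $\mu_g^\varphi=\cG_g^\gamma(\varphi;\cdot)/\cG_g^\gamma(\varphi;1)$ has a H\"older continuous potential.
\end{proposition}

Part (i) is known in Euclidean space \cite{JSW,Lac,Jego}. It is proved in our setting in Section \ref{sec:ent}, and (ii) is proved in Section \ref{sec:psh}. We write $\cG_g=\cG_g^\gamma$ and $\cD_g=\gamma\,\partial_\alpha\cG^\alpha_g|_{\alpha=\gamma}$. The quantum Mabuchi action is
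\[
\cS_{\rm M}(\varphi,g)=2\cJ_g(\mu^\varphi_g)+\frac2\theta\,\frac{\cD_g(\varphi;1)}{\cG_g(\varphi;1)} .
\]
For $n=1$ this is the action of \cite{LRV}, where the factor $1/\theta$ was discovered.

\begin{defth}\label{main}
For $\beta\in\R$, a metric $g$ conformal to $g_0$ and a measurable functional $F\ge0$, set
\[
\langle F\rangle_{{\rm ML},g}=\int_\R\E\Big[F(\varphi)\exp\big(-\beta\cS_{\rm M}(\varphi,g)-Q\kk_g(\varphi)-\Lambda\cG_g(\varphi;1)\big)\Big]dc,\qquad\varphi=c+X .
\]
\begin{description}
\item[1) Fixed volume.] The image of this measure under $y=\cG_g(\varphi;1)$ is
\[
\mathcal Z_g(\beta)\,y^{\mathbf s-1}e^{-\Lambda y}dy,\qquad \mathbf s=-\frac{Q\chi}\gamma-\frac{2\beta}\theta .
\]
The constant $\mathcal Z_g(\beta)\in(0,\infty]$ is finite if $\beta\in(\beta_-,\beta_+)$ and infinite if $\beta\notin[\beta_-,\beta_+]$.
\item[2) Total mass.] For $\beta\ne\beta_\pm$, the mass $\langle1\rangle_{{\rm ML},g}$ is finite if and only if
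\[
\beta_-<\beta<\min\Big(\beta_+,\,-\frac\chi4\Big(\frac{2d}{\gamma^2}-\frac{\gamma^2}{2d}\Big)\Big).
\]
\item[3) Weyl anomaly.] If $\hat g=e^wg$, then
\[
\langle F\rangle_{{\rm ML},\hat g}=\langle F(\cdot-\tfrac Q2w)\rangle_{{\rm ML},g}\,\exp\Big(\tfrac{Q^2}8\cE(w,w)+\tfrac{Q^2}2\kk_g(w)+\beta S^{\rm cl}_{\rm M}(\hat g,g)\Big).
\]
\end{description}
\end{defth}

We have left out the deterministic determinant that multiplies the integral in \cite{LRV}. For $n=1$ it accounts for the term $1$ in the central charge $1+6Q^2$. The following cases are worked out in Appendix \ref{app:ex}.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] If the K-energy is bounded below, then $\beta_+=\infty$. By \cite{BB}, this covers every class that contains a metric of constant scalar curvature.
\item[(b)] On a Riemann surface of genus $\mathbf h\ge1$, $(\beta_-,\beta_+)=(-\frac\kappa{4\mathbf h},\infty)$. If $c_1(M)=0$, then $(\beta_-,\beta_+)=(-\frac\kappa{4n},\infty)$.
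\item[(c)] On the blow-up $M_1$ of $\mathbb{CP}^2$ at a point, with $\omega_0\in c_1(M_1)$, we have $\beta_+=\kappa+2$.
\item[(d)] Let $M=M_1\times M_2$, with $M_2$ a del Pezzo surface of degree one, and let $\omega_0\in c_1(M)$ be a product form. The K-energy is unbounded below, and $\beta_+=\infty$.
\end{itemize}
\end{corollary}

From now on $\cG$, $\cD$ and $\mu$ refer to the field $X$ and the metric $g_0$. We put
\[
G=\cG(M),\qquad \cK_\gamma=\frac1\theta\Big(\frac{\cD(M)}G-\log G\Big)+\cJ(\mu),\qquad W=G^{Q\chi/\gamma}e^{-Q\kk(X)} .
\]

\begin{theorem}\label{th:int}
The expectation $\E[We^{-2\beta\cK_\gamma}]$ is finite if $\beta\in(\beta_-,\beta_+)$ and infinite if $\beta\notin[\beta_-,\beta_+]$.
\end{theorem}

\subsection{Proof of Definition-Theorem \ref{main} from Theorem \ref{th:int}}
Apply \eqref{cov} with $h'=-\frac Q2w$. The exponent $(n+\frac{\alpha^2}4-\frac{\alpha Q}2)w$ vanishes at $\alpha=\gamma$, and $\gamma$ times its derivative there is $-n\theta w$. So the change $(\varphi,g)\to(\varphi-\frac Q2w,\hat g)$ preserves $\cG$ and subtracts $n\theta w\,\cG$ from $\cD$. With \eqref{cocycle} we get
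\[
\cS_{\rm M}(\varphi-\tfrac Q2w,\hat g)=\cS_{\rm M}(\varphi,g)-S^{\rm cl}_{\rm M}(\hat g,g).
\]
Next, $e^{-Q\kk_{\hat g}(\varphi)}=e^{-Q\kk_g(\varphi)}e^{-\frac Q2\cE(w,\varphi)}$. By the Cameron--Martin formula and a translation of $c$, the last factor shifts $\varphi$ by $-\frac Q2w$ and multiplies the integral by $e^{Q^2\cE(w,w)/8}$. This proves 3).

It remains to prove 1) for $g=g_0$. With $y=e^{\gamma c}G$ we have $\cS_{\rm M}(c+X,g_0)=2\cK_\gamma+\frac2\theta\log y$ and $e^{-Q\kk(c+X)}=y^{-Q\chi/\gamma}W$. Changing variables from $c$ to $y$ gives 1), with $\mathcal Z_{g_0}(\beta)=\gamma^{-1}\E[We^{-2\beta\cK_\gamma}]$. The integral in $y$ converges exactly when $\mathbf s>0$, which gives 2).\qed

\section{Proof of Theorem \ref{th:int}: large deviations and bubbles}\label{sec:int}

\subsection{Setup and local estimates}
Appendix \ref{app:WN} realizes the field as $X=\lim_{t\to\infty}X_t$, where
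\[
X_t(x)=X_0(x)+\int_0^t\!\!\int_Mk_s(x,y)\,\mathsf N(ds,dy).
\]
Here $\mathsf N$ is a white noise, and $k_s(x,y)=0$ for $|x-y|>e^{-s}$. The Gaussian field $X_0$ is independent of $\mathsf N$, with $\E|X_0(x)-X_0(y)|^2\le C|x-y|$. The covariance $\mathsf q_s$ of the layer $s$ satisfies
\begin{equation}\label{layer}
\mathsf q_s(x,y)=\mathsf q(e^s|x-y|)+O(e^{-s}),\qquad|\nabla\mathsf q_s|\le Ce^s,
\end{equation}
with $\mathsf q$ smooth, compactly supported and $\mathsf q(0)=1$. Let $\cF_t$ be generated by $X_0$ and the noise up to time $t$. From \eqref{layer},
\begin{equation}\label{covinc}
\Cov\big((X_t-X_s)(x),X(y)\big)=\int_s^t\mathbf 1_{\{|x-y|<e^{-u}\}}du+O(1).
\end{equation}
By the Dudley and Borell--TIS inequalities, the oscillation of $(s,y)\mapsto X_s(y)$ on $\{|s-t|\le L,\ |y-x|\le Le^{-t}\}$ has Gaussian tails, uniformly in $(t,x)$ for fixed $L$. We use this freely.

Let $m_t$ be $e^{dt}$ times the Wick-ordered GMC of $X-X_t$ with respect to $\vv$. Up to a factor bounded above and below,
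\begin{equation}\label{factor}
\cG(dx)\asymp e^{\gamma(X_t(x)-Qt)}m_t(dx).
\end{equation}
Kahane's inequality and the standard moment bounds for GMC \cite{RV,BP} give, for all real $p<2d/\gamma^2$ and $r\le Le^{-t}$,
\begin{equation}\label{mom}
\E\big[m_t(b(x,r))^p\big]\le C_{p,L}\,(e^tr)^{\xi(p)},\qquad\xi(p)=\gamma Qp-\tfrac12\gamma^2p^2 .
\end{equation}
In particular $1/G$ has all moments, and $W\in L^p$ for some $p>1$ by \eqref{chi}.

Fix nested Borel partitions $\cC_k$ of $M$, with $\cC_0=\{M\}$, such that each \emph{cube} $B\in\cC_k$ has diameter at most $Ce^{-k}$ and contains a ball $b(x_B,ce^{-k})$; see \cite{HK}. We write $k_B=k$, and let $O_B$ be the oscillation of $X_k$ on $B$. The local entropy of $B$ is
\[
H(B)=\frac{\cD(B)}{\cG(B)}-\log\cG(B)-\theta dk_B .
\]
Thus $\cK_\gamma=H(M)/\theta+\cJ(\mu)$. Since $\cD$ is additive, any finite partition of $M$ into cubes gives
\begin{equation}\label{chain}
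H(M)=\sum_B\mu(B)\big(H(B)+\theta dk_B+\log\mu(B)\big).
\end{equation}
A superscript $h$ means that the deterministic continuous function $h$ has been added to $X$ and to $X_k$. The constants in the next two statements do not depend on $h$ or $B$.

\begin{theorem}\label{th:H}
For $B\in\cC_k$ and $x\ge1$,
\[
\P\big(|H^h(B)|>C(O^h_B+x)\,\big|\,\cF_k\big)\le Ce^{-x}.
\]
Given $\cF_k$, the variable $H^h(B)$ depends only on the noise within distance $e^{-k}$ of $B$.
\end{theorem}

\begin{theorem}\label{th:Y}
There is $k_0$ with the following property. For $B\in\cC_k$ with $k\ge k_0$, there is a function $Y_B\ge1$ of $m_k|_B$ such that $\E e^{Y_B/2}\le C$ and
\[
\|\mu^h_B-\sigma_B\|\le C(O_B^h+Y_B).
\]
\end{theorem}

We shall compare the quantum and classical energies as follows. The entropy of a mixture of $N$ measures is within $\log N$ of the average of their entropies. So Lemma \ref{lem:K} shows that, if all $t_i\le T$ and $1\le D\le T$,
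\begin{equation}\label{compare}
\Big|H(M)-\theta d\sum_iz_it_i\Big|+\|\mu-\nu_{\bb,z}\|\le D
\ \Longrightarrow\ |\cK_\gamma-\cK(\nu_{\bb,z})|\le C\Big(\frac DT\Big)^{2^{-n}}T+C_N .
\end{equation}

\subsection{Reduction to finitely many bubbles}
Given $\delta>0$ and $T\ge1$, let $\Omega_\bb$ be the event that, for all $i$,
\[
\mu(b_i)\ge1/T\qquad\text{and}\qquad\log G\le\gamma\big(X_{t_i}(x_i)-Qt_i\big)+\delta T .
\]

\begin{proposition}\label{prop:red}
For all $L,\delta>0$ there are $N_0,L',c_0>0$ such that, for large $T$, the following holds with probability at least $1-e^{-LT}$. For some $N\le N_0$ there is a set of configurations of $N$ balls, of $d\bb$-measure at least $c_0$, each of which satisfies
\[
\max_it_i\le L'T,\qquad\Omega_\bb\text{ occurs},\qquad\min_z|\cK_\gamma-\cK(\nu_{\bb,z})|\le\delta T .
\]
\end{proposition}

\begin{proof}
For $1<p<2d/\gamma^2$ we have $\xi(p)>d$, so $\E\sum_{B\in\cC_k}\cG(B)^p\le Ce^{-ck}$. As $1/G$ has all moments, we can choose $L_1\ge1$ such that, for large $T$, with probability at least $1-e^{-(L+1)T}$,
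\begin{itemize}
\item[(a)] every cube of generation at least $L_1T$ has $\mu$-mass at most $e^{-T}$.
\end{itemize}
Put $L'=3L_1$. Let $\eta\in(0,1)$ be small, $D=\lceil\eta T\rceil$ and $J=\lceil L_1/\eta\rceil$. Then $L_1T\le JD\le L'T$ for large $T$. We use only the generations $0,D,\dots,JD$, and \emph{children} are taken in this sequence. A cube $B\ne M$ is \emph{good} if
\[
|H(B)|+Y_B+\log_+m_{k_B}(B)\le C_1D ,
\]
and \emph{bad} otherwise. By Theorems \ref{th:H} and \ref{th:Y} and by \eqref{mom}, we can fix $C_1$, independently of $L,\delta,\eta$, so that
\[
\P(B\text{ is bad}\,|\,\cF_{k_B})\le Ce^{-(d+1)D}\quad\text{on }\{O_B\le D\}.
\]
For $\eta$ small, then $q$ large, then $T$ large, we claim that (a) and the next three properties all hold with probability at least $1-e^{-LT}$. The constant $C_2$ is large and fixed.
\begin{itemize}
\item[(b)] $O_B\le D$ and $|H(B)|+\|\mu_B-\sigma_B\|\le T^2$ for all the cubes $B\neq M$ in use.
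\item[(c)] $\gamma|X_{t'}(x')-X_t(x)|\le\delta T/2$ whenever $0\le t\le t'\le\min(t+2D,L'T)$ and $|x-x'|\le C_2e^{-t}$.
\item[(d)] No cube has more than $q$ bad children.
\end{itemize}
Indeed, by a union bound, (b) fails with probability at most $\exp(CL'T-c\eta^2T^2)$. The increments in (c) have variance at most $CD$. Discretizing $(t,x,t',x')$ shows that (c) fails with probability at most $\exp(CL'T-c\delta^2T/\eta)$. For (d), note that given $\cF_k$, the bad events in generation $k$ have dependence range $Ce^{-k}$. Any $q$ cubes therefore contain $q/C$ independent ones. Each cube has at most $Ce^{dD}$ children. So the probability that (b) holds and (d) fails is at most $Ce^{dL'T}(Ce^{-D})^{q/C}$. This proves the claim.

Assume (a)--(d). Start from $M$, and keep replacing each bad cube by its children until generation $JD$ is reached. Call \emph{nodes} the cubes that have been subdivided, including $M$. There are at most $N_0=Jq^J$ nodes. We obtain a partition of $M$ into good children of nodes and at most $q^J$ bad cubes of generation $JD$. By (a) and (b), the latter contribute $o(1)$ to all the sums below.

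Let $z_B$ be the total $\mu$-mass of the good children of the node $B$. The partition has at most $e^{CD}$ cubes, so the terms $\mu(B)\log\mu(B)$ in \eqref{chain} add up to $O(D)$. A good child $B'$ of $B$ satisfies $\|\mu_{B'}-\sigma_B\|\le CD$, by Theorem \ref{th:Y} and Lemma \ref{lem:K}(ii). Discard the nodes with $z_B<1/T$, and normalize the remaining weights to a probability vector $z'$. This causes an error $O(N_0L')$. Hence, for large $T$,
\begin{equation}\label{approx}
\Big|H(M)-\theta d\sum_Bz'_Bk_B\Big|+\Big\|\mu-\sum_Bz'_B\sigma_B\Big\|\le CD .
\end{equation}

For each remaining node $B\ne M$, take a ball $b(y_B,r_B)\supset B$ with $r_B=Ce^{-k_B}$. If $M$ remains, take for it a ball $b(y_M,r_M)$ with $r_M=1/3$ and $\mu$-mass at least $c$. Consider all the configurations that have, for each remaining node, one ball $b(x_i,r_i)$ with $|x_i-y_B|\le r_B$ and $2r_B\le r_i\le3r_B$. They form a set of measure at least $c_0$. They satisfy $\mu(b_i)\ge1/T$ and $t_i\le L'T$. By \eqref{approx}, Lemma \ref{lem:K}(ii) and \eqref{compare},
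\[
|\cK_\gamma-\cK(\nu_{\bb,z'})|\le C\eta^{2^{-n}}L'T+C_N\le\delta T
\]
if $\eta$ is small and $T$ is large.

Finally, each remaining node $B$ has a good child $B'$ with $\mu(B')\ge e^{-CD}$. By \eqref{factor},
\[
\log G\le\log\cG(B')+CD\le\gamma\big(X_{k_B+D}(x_{B'})-Qk_B\big)+CD .
\]
For small $\eta$, this and (c) give the second condition of $\Omega_\bb$.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:up}
Fix $N,L',\delta$. Uniformly over configurations with $\max t_i\le L'T$,
\[
\E[W\mathbf 1_{\Omega_\bb}]\le\exp\big(-\cA(\bb)+2Q\delta T/\gamma+o(T)\big).
\]
\end{lemma}

\begin{proof}
In this proof $V$ denotes a varying random variable, each of whose moments is bounded uniformly in $\bb$. For instance $W\le VG^{Q\bar\chi/\gamma}$. Order the balls so that $r_1\le\dots\le r_N$, write $\tau=\tau(\bb)$, and redefine $\rho_1=e^{-\tau}$. Then all $\rho_i\le e^{-\tau}$ and $\sum_i\log(\rho_i/r_i)=\ell(\bb)-\tau$.

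Let $I=\{i:r_i\le\rho_i/10\}$ and $s_i=\log(10/\rho_i)$. Define
\[
\Gamma=e^{\gamma(X_\tau(x_1)-Q\tau)},\qquad U_i=m_{s_i}(b_i)\ \ (i\in I),\qquad U_i=1\ \ (i\notin I).
\]
These variables are independent. Indeed, $\Gamma$ is $\cF_\tau$-measurable, while $U_i$ uses only the noise at points $(s,y)$ with $s\ge s_i>\tau$ and $|y-x_i|\le r_i+e^{-s}$. If two indices $j<i$ of $I$ shared such a point, we would have $|x_i-x_j|\le2r_i+2e^{-s_i}\le\frac25\rho_i$. This contradicts $d_{ij}\ge\rho_i$.

For $i\in I$, \eqref{factor} and \eqref{mom} give $\mu(b_i)\le\cG(b_i)/\cG(b(x_i,e^{-s_i}))\le VU_i$. So, on $\Omega_\bb$,
\begin{equation}\label{u1}
1\le TVU_i\qquad\text{for all }i.
\end{equation}
If $N\ge2$, the triangle inequality gives an index $j\ge2$ with $\rho_j\ge e^{-\tau}/N$. If $N=1$, put $j=1$; in that case $U_1=1$. We claim that, on $\Omega_\bb$,
\begin{equation}\label{u2}
G/\Gamma\le Te^{\delta T}VU_i\qquad\text{for }i\in\{1,j\}.
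\end{equation}
If $i\in I$, this follows from $G\le T\cG(b_i)$ and \eqref{factor}, because $s_i=\tau+O_N(1)$. If $i\notin I$, then $t_i=\tau+O_N(1)$, and it follows from the second condition of $\Omega_\bb$.

Since $1\le\bar\chi<2$, we have $(G/\Gamma)^{\bar\chi}\le\max(1,G/\Gamma)^2$. Thus \eqref{u1} and \eqref{u2} yield
\[
W\mathbf 1_{\Omega_\bb}\le V\Big(T^{N+1}e^{2\delta T}\,\Gamma^{\bar\chi}\prod_iU_i\Big)^{Q/\gamma}.
\]
Take $p>1$ with $pQ/\gamma<2d/\gamma^2$. H\"older's inequality, independence and \eqref{mom} bound the expectation by
\[
C_{p,N}\big(T^{N+1}e^{2\delta T}\big)^{Q/\gamma}\exp\Big(-\tfrac1p\,\xi\big(\tfrac{p\bar\chi Q}\gamma\big)\tau-\tfrac1p\,\xi\big(\tfrac{pQ}\gamma\big)(\ell(\bb)-\tau)\Big).
\]
Now $\xi(aQ/\gamma)=\frac{Q^2}2(1-(a-1)^2)$, so the exponent equals $-\cA(\bb)$ at $p=1$. As $\ell(\bb)\le NL'T$, the lemma follows on letting $p\downarrow1$.
\end{proof}

\begin{proof}[Proof of finiteness in Theorem \ref{th:int}]
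Let $\beta\in(\beta_-,\beta_+)$ be nonzero, and let $E_T=\{-\beta\cK_\gamma\ge|\beta|T\}$. On $E_T$, the configurations given by Proposition \ref{prop:red} satisfy $\max_ze^{-2\beta\cK(\nu_{\bb,z})}\ge e^{2|\beta|(1-\delta)T}$. Using $W\in L^p$ on the exceptional event, then Fubini's theorem and Lemma \ref{lem:up}, we get
\[
\E[W\mathbf 1_{E_T}]\le Ce^{-cLT}+e^{-2|\beta|(1-\delta)T+2Q\delta T/\gamma+o(T)}\sum_{N\le N_0}Z_N(\beta).
\]
Since $L$ and $\delta$ are arbitrary, $\E[W\mathbf 1_{E_T}]\le e^{-2|\beta|T+o(T)}$. Therefore $\E[We^{-2a\beta\cK_\gamma}]<\infty$ for all $a\in[0,1)$, which is the claim.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:low}
Fix $N$ and $\delta$. Uniformly over $z$ and over configurations with $\max t_i\le T$,
\[
\E\Big[W;\ |\cK_\gamma-\cK(\nu_{\bb,z})|\le\delta T,\ \min_i\mu(b_i)\ge\tfrac1{2T}\Big]\ge e^{-\cA(\bb)-o(T)} .
\]
\end{proposition}

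\begin{proof}
Constants may depend on $N$. Let $D=T^{2/3}$ and $\tau=\tau(\bb)$.

\emph{Step 1: the shift.} Treat the balls in order of increasing radius. For a small $c\le1/6$, a volume count lets us choose points $y_i\in b(x_i,r_i/2)$ with $|y_i-y_j|\ge6c\max(r_i,r_j)$ for $i\neq j$. The balls $b_i'=b(y_i,3cr_i)\subset b_i$ are disjoint. Put $u_i=-\log(cr_i)$. The configuration of the balls $b(y_i,e^{-u_i-D})$ has length $\ell(\bb)+O(D)$. Write $e^{-s_i}$ for its numbers $\rho_i$. For $a\in[0,2/\gamma]^N$ define
\[
\Xi_a=Q\sum_i(X_{u_i+D}-X_{s_i})(y_i)+Q(\bar\chi-1)(X_\tau-X_0)(y_1)+\sum_ia_i(X_{u_i+D}-X_{u_i})(y_i),
\]
and $h_a(x)=\Cov(\Xi_a,X(x))$. Apply \eqref{covinc} and \eqref{active}, counting $x$ among the centers when defining generic scales. This gives
\begin{equation}\label{varXi}
\Var\Xi_a=Q^2\big(\ell(\bb)+(\bar\chi^2-1)\tau\big)+o(T),
\end{equation}
and $h_a=h_0+\sum_ia_i\lambda_i$, where
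\begin{align*}
h_0(x)&=Q\log\tfrac1{\varrho(x)}+Q(\bar\chi-1)\min\big(\tau,\log_+\tfrac1{|x-y_1|}\big)+O(1),\\
\varrho(x)&=\min_i\max\big(e^{-u_i-D},|x-y_i|\big),\\
\lambda_i(x)&=\min\big(D,\log_+\tfrac{cr_i}{|x-y_i|}\big)+O(1).
\end{align*}
Moreover $\lambda_i$ vanishes outside $b_i'$, and $\|h_a\|_{L^1}=O(1)$.

\emph{Step 2: a Whitney partition.} Let $\mathcal W$ consist of the maximal cubes with $k_B\ge k_0$ and $e^{-k_B}\le\inf_B\varrho$. On such a cube $\varrho\asymp e^{-k_B}$, and $h_a$ has bounded oscillation. There are $O(1)$ of them in each of $O(T)$ generations. A cube of $\mathcal W$ that meets $b_i'$ has $t_i-C\le k_B\le t_i+D+C$.

Restrict $a$ to a grid of mesh $1/T$. By Theorems \ref{th:H} and \ref{th:Y}, \eqref{mom} and a union bound, with probability at least $1/2$ for large $T$, all the quantities
\[
|\kk(X)|,\quad\sup_B|X_{k_B}|,\quad|\log m_{k_B}(B)|,\quad|H^{h_a}(B)|,\quad\|\mu_B^{h_a}-\sigma_B\|\qquad(B\in\mathcal W)
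\]
are at most $T^{3/5}$. We work on this event.

\emph{Step 3: adjusting the masses.} Let $\Theta=e^{\gamma Q(\bar\chi-1)\tau}$. By \eqref{factor}, $\cG^{h_0}(M)\le\Theta e^{CT^{3/5}}$. The cube of $\mathcal W$ that contains $y_i$ lies in $b_i'$, has $\cG^{h_0}$-mass at least $\Theta e^{-CT^{3/5}}$, and $\lambda_i=D+O(1)$ on it.

The quantity $\log(\cG^{h_a}(b_i')/\Theta)$ depends only on $a_i$ and is $CD$-Lipschitz. It is at most $CT^{3/5}$ at $a_i=0$, and at least $2D-CT^{3/5}$ at $a_i=2/\gamma$. So some $a$ in the grid satisfies
\[
\cG^{h_a}(b_i')=(1+o(1))(z_i+1/T)\,\Theta e^D\qquad\text{for all }i.
\]
The mass outside $\bigcup b_i'$ is at most $\Theta e^{CT^{3/5}}$. Hence $\mu^{h_a}(b_i')=(1+o(1))(z_i+1/T)$, and $\log W^{h_a}=Q^2\chi(\bar\chi-1)\tau+o(T)$. Applying \eqref{chain} and Lemma \ref{lem:K}(ii) to $\mathcal W$, we find
\[
H^{h_a}(M)=\theta d\sum_iz_it_i+o(T),\qquad\|\mu^{h_a}-\nu_{\bb,z}\|=o(T).
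\]
Let $E$ be the event in the statement, intersected with $\{\log W\ge Q^2\chi(\bar\chi-1)\tau-o(T)\}$. By \eqref{compare}, $X+h_a\in E$.

\emph{Step 4: the cost.} The grid has $O(T^N)$ points, so some deterministic $a$ satisfies $\P(X+h_a\in E)\ge cT^{-N}$. By the Cameron--Martin formula and H\"older's inequality, for every $p>1$,
\[
cT^{-N}\le\E\big[\mathbf 1_Ee^{\Xi_a-\frac12\Var\Xi_a}\big]\le\P(E)^{1-1/p}e^{\frac{p-1}2\Var\Xi_a}.
\]
Letting $p\downarrow1$ gives $\P(E)\ge e^{-\frac12\Var\Xi_a-o(T)}$. By \eqref{varXi},
\[
Q^2\chi(\bar\chi-1)\tau-\tfrac12\Var\Xi_a=-\cA(\bb)+o(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of divergence in Theorem \ref{th:int}]
Suppose that $\E[We^{-2\beta\cK_\gamma}]<\infty$. For any probability measure $\mu$, Markov's inequality gives $\vv\{x:\mu(b(x,r))\ge\frac1{2T}\}\le CTr^d$. So the configurations with $\max t_i\le T$ and $\min\mu(b_i)\ge\frac1{2T}$ have $d\bb$-measure at most $(CT^2)^N$. Apply Proposition \ref{prop:low} with the maximizing $z$ and integrate over $\bb$:
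\[
\int_{\max t_i\le T}e^{-\cA(\bb)}\max_ze^{-2\beta\cK(\nu_{\bb,z})}d\bb\le e^{2|\beta|\delta T+o(T)}\,\E[We^{-2\beta\cK_\gamma}] .
\]
As $\delta$ is arbitrary, the left side is at most $e^{o(T)}$. Let $a\in(0,1)$. By H\"older's inequality and Lemma \ref{lem:tree}, the shell $\{T-1\le\max t_i\le T\}$ contributes at most $e^{-(1-a)\kappa T+o(T)}$ to $Z_N(a\beta)$. Thus $Z_N(a\beta)<\infty$ for all $N$, and $\beta\in[\beta_-,\beta_+]$.
\end{proof}

\section{The local entropy: proof of Theorem \ref{th:H}}\label{sec:ent}

We start with an $L^p$ martingale estimate, of the kind used in \cite{JSW}. Let $B\in\cC_k$ and $\varepsilon\ge0$. Let $R_j$ be the average of $X_{k+j}-X_k$ on $g$-spheres of radius $\varepsilon$, with no averaging if $\varepsilon=0$. Set
\[
I_j^\varepsilon(\alpha,f)=e^{dk}\int_Bf\,e^{\alpha R_j-\frac{\alpha^2}2\E R_j^2}\,d\vv .
\]

\begin{lemma}\label{lem:Lp}
There are $p>1$ and a disc centered at $\gamma$ such that, for $\alpha$ in this disc, $I_j^\varepsilon$ converges in $L^p$ as $j\to\infty$, and
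\[
\|I^\varepsilon_\infty(\alpha,f)-I_j^\varepsilon(\alpha,f)\|_{L^p}\le C_g\,e^{-cj}\|f\|_\infty\qquad\text{whenever }e^{-k-j}\ge\varepsilon .
\]
\end{lemma}
\begin{proof}
Take $p\in(1,2]$ with $p\gamma^2<2d$. Split $I^\varepsilon_{j+1}-I^\varepsilon_j$ over the $O(e^{dj})$ cubes of $\cC_{k+j}$ in $B$. Given $\cF_{k+j}$, the pieces are centered, and they fall into a bounded number of families of independent variables. The field $R_{j+1}-R_j$ has bounded variance, and $\E R_j^2\le j+C$. The von Bahr--Esseen inequality gives
\[
\E|I^\varepsilon_{j+1}-I^\varepsilon_j|^p\le C_g\|f\|^p_\infty\exp\Big(-j(p-1)\big(d-\tfrac p2(\operatorname{Re}\alpha)^2\big)+\tfrac{jp}2(\operatorname{Im}\alpha)^2\Big).
\]
This decays geometrically for $\alpha$ near $\gamma$. If $\varepsilon>0$, treat all the layers after the last $j$ with $e^{-k-j}\ge\varepsilon$ as one step. This step has range $O(\varepsilon)$. Its variance is bounded because spheres have finite logarithmic energy. So the same bound applies to it.
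\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:def}(i)]
By \eqref{layer}, $\Cov(X(x),X(y))+\log|x-y|$ extends continuously to $M^2$. Small spheres are asymptotically Euclidean. Hence, for $g=e^wg_0$, the function $\E X_{g,\varepsilon}^2+\log\varepsilon$ converges uniformly to $\varpi+w/2$, where $\varpi$ is continuous and does not depend on $w$.

The regularized integral equals $I_\infty^\varepsilon(\alpha,f_\varepsilon)$ with $B=M$, for an $\cF_0$-measurable function $f_\varepsilon$. This function converges uniformly, and with all moments, to
\[
f_0=f\exp\Big(\alpha(X_0+h)+\tfrac{\alpha^2}2\big(\varpi+\tfrac w2-\E X_0^2\big)+nw\Big).
\]
For fixed $j$, $I_j^\varepsilon(\alpha,f_\varepsilon)\to I_j^0(\alpha,f_0)$ in $L^p$. By Lemma \ref{lem:Lp} the same holds for $j=\infty$, uniformly in $\alpha$. Cauchy's formula gives convergence of the derivatives, and \eqref{cov} is read off from $f_0$.
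\end{proof}

\begin{proof}[Proof of Theorem \ref{th:H}]
Condition on $\cF_k$ and write $O=O^h_B$. Put
\[
F(\alpha)=e^{(d+\alpha^2/2)k-\alpha(X_k+h)(x_B)}\,\cG^\alpha(X+h;\mathbf 1_B).
\]
Then $H^h(B)=\gamma F'(\gamma)/F(\gamma)-\log F(\gamma)$. Also $F(\alpha)=I^0_\infty(\alpha,e^{\alpha f_1+\alpha^2f_2})$, where $f_1,f_2$ are $\cF_k$-measurable, $|f_1|\le O$ and $|f_2|\le C$. This gives the locality statement.

Let $F_j(\alpha)=I_j^0(\alpha,e^{\alpha f_1+\alpha^2f_2})$, with $j\ge1$. Differentiating under the integral,
\[
|F_j'(\gamma)|\le\Big(O+Cj+\sup_B|X_{k+j}-X_k|\Big)F_j(\gamma).
\]
Suppose $j\ge x$. With probability at least $1-Ce^{-x}$ we have, at $\alpha=\gamma$,
\[
|\log F|\le C(O+x),\qquad|F-F_j|+|F'-F_j'|\le e^{C(O+x)-cj},\qquad\sup_B|X_{k+j}-X_k|\le Cj .
\]
The first bound comes from \eqref{mom}, the second from Lemma \ref{lem:Lp} and Cauchy's formula, and the third from a union bound over the cubes of $\cC_{k+j}$ in $B$. Choose $j=\lceil C'(O+x)\rceil$ with $C'$ large. Then $|F-F_j|+|F'-F_j'|\le F$, so $|F'|\le CjF$ and $|H^h(B)|\le C(O+x)$.
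\end{proof}

\section{Plurisubharmonic functions against GMC: proof of Theorem \ref{th:Y}}\label{sec:psh}

The growth of a psh function from one scale to the next never increases when we zoom in, and it is halved on at least one subcube. At a positive fraction of the scales, GMC gives a definite share of its mass to every subcube. Together these facts force the growth to decay exponentially on average.

\subsection{Deterministic estimates}\label{sec:det}
Cover $M$ by finitely many holomorphic charts in which $\omega_0=dd^c\psi_0$. Take $k_0$ so large that each cube of $\cC_{k_0}$ lies well inside a chart, and use that chart for all its subcubes. Let $u$ be $\omega_0$-psh and $v=u+\psi_0$. Let $\bar v(x,r)$ be the maximum of $v$ on the closed coordinate ball $\mathbb B(x,r)$. It is convex and nondecreasing in $\log r$. So
\[
\nn(x,r)=\bar v(x,3r)-\bar v(x,r)
\]
is nondecreasing in $r$. It is bounded uniformly in $u$, because $\omega_0$-psh functions modulo constants form a compact set in $L^1$. The submean inequality, on the ball of radius $2r$ around a point where $\bar v(x,r)$ is attained, gives
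\begin{equation}\label{harnack}
\frac1{|\mathbb B(x,r)|}\int_{\mathbb B(x,r)}\big(\bar v(x,3r)-v\big)\le2^d\,\nn(x,r).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:K}(ii)]
Since $\nn\le C$, doubling $r$ changes $\sup_{b(x,r)}u$ by at most $C$. By \eqref{harnack}, $\int u\,d\nu=\sup_{b(x,r)}u+O_L(1)$ if $\nu$ is $L$-round at $(x,r)$. For radii too large for the charts, both facts follow from compactness. The lemma follows.
\end{proof}

Let $r_k=C_0e^{-k}$ bound the diameters of the cubes of $\cC_k$, both in the charts and for $g_0$. For $B\in\cC_k$ put $\nn(B)=\sup_{x\in B}\nn(x,r_k)$. Then $\nn(B')\le\nn(B)\le C$ for every subcube $B'$ of $B$.

\begin{lemma}\label{lem:half}
There is an integer $l$, independent of $u$, such that for all $B\in\cC_k$ with $k\ge k_0$:
\begin{itemize}
\item[(i)] some $B'\in\cC_{k+l}$ contained in $B$ has $\nn(B')\le\nn(B)/2$;
\item[(ii)] if $B_j(x)$ is the cube of generation $k+jl$ that contains $x\in B$, then
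\[
\Big|u(x)-\int u\,d\sigma_B\Big|\le Ce^{-k}+C\sum_{j\ge0}\nn(B_j(x)).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $x$ maximize $v$ on a ball $\mathbb B(x_B,cr_k)\subset B$, and let $B'\in\cC_{k+l}$ contain $x$. For $y\in B'$,
\[
\bar v(y,r_k)-\bar v(y,r_{k+l})\le\bar v(x_B,2r_k)-\bar v(x_B,cr_k)\le C\nn(B),
\]
with $C$ independent of $l$. By convexity, $\nn(y,r_{k+l})\le C\nn(B)/l$. Take $l$ large.

(ii) By \eqref{harnack}, $\int(\sup_Bv-v)\,d\sigma_B\le C\nn(B)$, and the same holds with $\sigma_{B_1(x)}$ in place of $\sigma_B$. Hence $\sup_Bv-\sup_{B_1(x)}v\le C\nn(B)$. Iterate, and note that $\sup_{B_j(x)}v\to v(x)$ by upper semicontinuity.
\end{proof}

\subsection{GMC is doubling at many scales}
Fix $B\in\cC_k$ with $k\ge k_0$. Write $m=m_k$ and $k_j=k+jl$. For $x\in B$ let
\[
\pi_j(x)=\min\big\{m(B')/m(B_j(x)):\ B'\in\cC_{k_{j+1}},\ B'\subset B_j(x)\big\}.
\]

\begin{lemma}\label{lem:doub}
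For all $J\ge1$, \ $\E\,m\big\{x\in B:\sum_{j<J}\pi_j(x)<cJ\big\}\le Ce^{-cJ}$.
\end{lemma}
\begin{proof}
By Girsanov's theorem, it suffices to fix $x$ and to bound the probability that $\sum_{j<J}\pi_j(x)<cJ$ when $m$ is replaced by
\[
m^x(dy)=e^{\gamma^2\Cov((X-X_k)(x),(X-X_k)(y))}m(dy).
\]
Let $b_j=b(x,r_{k_j})\supset B_j(x)$. On $b_0$ we have $m^x\asymp(e^k|x-\cdot|)^{-\gamma^2}m$.

Each cube $B'$ in the definition of $\pi_j(x)$ contains a ball $b_{B'}$ of radius $c_1e^{-k_j}$ at distance at least $c_1e^{-k_j}$ from $x$. Put
\[
\delta_j=\log\frac{m^x(b_j)}{m^x(b_{j+1})},\qquad\zeta_j=\log\Big(1+\max_{B'}\frac{m^x(b_j\setminus b_{j+1})}{m^x(b_{B'})}\Big).
\]
One of the $B'$ lies in $b_{j+1}$, so $\delta_j\le\zeta_j$. Also $\pi_j\ge e^{-\zeta_j}(1-e^{-\delta_j})\ge e^{-2\zeta_j}\delta_j$. For every $K>0$ we obtain
\begin{equation}\label{sumpi}
\sum_{j<J}\pi_j\ge e^{-2K}\Big(\log\frac{m^x(b_0)}{m^x(b_J)}-\sum_{j<J}\zeta_j\mathbf 1_{\{\zeta_j>K\}}\Big).
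\end{equation}

Since $Q>\gamma$, we have $\xi(p)>\gamma^2p$ for small $p\in(0,1)$. Summing \eqref{mom} over annuli gives $\E m^x(b_J)^p\le Ce^{-cJ}$. Moreover $\E m^x(b_0)^{-1}\le C$. So there is $c_2>0$ such that the logarithm in \eqref{sumpi} exceeds $2c_2J$, except with probability $Ce^{-cJ}$.

For the last sum in \eqref{sumpi}, we claim that there is $\lambda>0$ such that
\begin{equation}\label{zeta}
\E\exp\Big(\lambda\sum_{j\in I}\zeta_j\Big)\le C^{|I|}\qquad\text{for every finite set }I.
\end{equation}
The variable $\zeta_j$ involves only an annulus on which $|x-y|\asymp e^{-k_j}$. Fix a large constant $j_0$. Then $\zeta_j\le\zeta_j'+\gamma O_j+C$, where $\zeta_j'$ is defined with $m_{k_j+j_0}$ in place of $m^x$, and $O_j$ is the oscillation of $X_{k_j+j_0}-X_k$ on $b_j$.

By \eqref{mom}, $\E e^{\zeta'_j}\le C$. The variable $\zeta_j'$ uses only the noise above a slightly larger annulus, so the $\zeta'_j$ split into a bounded number of families of independent variables. The sum $\sum_{j\in I}O_j$ has mean at most $C|I|$. It is the supremum of a centered Gaussian process whose variance, by \eqref{layer}, is at most
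\[
C\int_0^\infty\Big(\sum_{j\in I}e^{(s-k_j)/2}\mathbf 1_{\{s\le k_j+j_0\}}\Big)^2ds\le C|I| .
\]
The Borell--TIS and H\"older inequalities now give \eqref{zeta}. Expanding the product below, we get
\[
\E\exp\Big(\frac\lambda2\sum_{j<J}\zeta_j\mathbf 1_{\{\zeta_j>K\}}\Big)\le\E\prod_{j<J}\big(1+e^{-\lambda K/2}e^{\lambda\zeta_j}\big)\le(1+Ce^{-\lambda K/2})^J .
\]
For large $K$, the last sum in \eqref{sumpi} is thus at most $c_2J$, except with probability $e^{-cJ}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:Y} and of Proposition \ref{prop:def}(ii)}
By Lemma \ref{lem:half}(i), the $m$-average of $\nn(B_{j+1}(\cdot))$ over a cube $B_j$ is at most $e^{-\pi_j/2}\nn(B_j)$. As $\pi_j$ is constant on $B_j$, induction gives
\[
\int_B\nn(B_J(x))\exp\Big(\frac12\sum_{j<J}\pi_j(x)\Big)m(dx)\le Cm(B).
\]
Therefore, simultaneously for all $u$,
\[
\int_B\nn(B_J(x))\,m(dx)\le\epsilon_J:=Ce^{-cJ/2}m(B)+C\,m\Big\{x\in B:\sum_{j<J}\pi_j(x)<cJ\Big\}.
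\]
Lemma \ref{lem:doub} gives $\E\epsilon_J\le Ce^{-2c_3J}$ for some $c_3>0$. Define $Y_B$ by
\[
e^{Y_B}=e+m(B)^{-1}\sum_{J\ge0}e^{c_3J}\epsilon_J .
\]
It depends only on $m|_B$, and $\E e^{Y_B/2}\le C$ by the Cauchy--Schwarz inequality. By \eqref{factor}, $\mu_B^h\le Ce^{\gamma O_B^h}m_B$. Hence
\begin{equation}\label{decay}
\int\nn(B_J(x))\,\mu_B^h(dx)\le C\min\big(1,e^{\gamma O^h_B+Y_B-c_3J}\big).
\end{equation}
Summing over $J$ and using Lemma \ref{lem:half}(ii) proves Theorem \ref{th:Y}.

By \eqref{cov}, every measure $\mu_g^\varphi$ is of the form $\mu^h$. Let $\nu_J=\sum\mu^h(B')\sigma_{B'}$, the sum being over $B'\in\cC_{k_0+Jl}$. Lemma \ref{lem:half}(ii) for the cubes $B'$, and \eqref{decay} for the cubes of $\cC_{k_0}$, give $\|\mu^h-\nu_J\|\le C_*e^{-cJ}$ with $C_*$ almost surely finite. Since $\nu_J\le Ce^{dlJ}\sigma$, any two $\omega_0$-psh functions satisfy
\[
\Big|\int(u-u')\,d\mu^h\Big|\le2C_*e^{-cJ}+Ce^{dlJ}\|u-u'\|_{L^1}.
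\]
Optimize in $J$ and apply Theorem \ref{th:DN}. By Lemma \ref{lem:K}(i) we also have $\cJ(\mu^h)=\lim\cJ(\nu_J)$, so this quantity is measurable.\qed

\appendix
\section{White noise decomposition}\label{app:WN}

We combine finite speed of propagation, as in \cite{Bau}, with the damping of the first scales used in \cite{JSW}. Let $A=\sqrt{1-\Delta}$. Choose an even real Schwartz function $\psi$ whose Fourier transform is supported in $[-1,1]$, normalized so that $a_n\psi(u)^2u^{d-1}du$ is the law of a random variable $U>0$.

By finite speed of propagation, the kernel of $\psi(e^{-s}A)$ vanishes for $|x-y|>e^{-s}$. By the semiclassical functional calculus \cite[Chapter 14]{Zwo}, the kernel of $e^{-ds}\psi^2(e^{-s}A)$ satisfies \eqref{layer}, where $\mathsf q(|\cdot|)$ is the inverse Fourier transform of $\psi^2(|\cdot|)$ on $\R^d$. We have $\mathsf q(0)=1$ because $a_n=|S^{d-1}|/(2\pi)^d$.

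For $K\ge1$, let $k_s$ be the kernel of $(1-Ke^{-s})_+^{1/2}e^{-ns}\psi(e^{-s}A)$. The layers still satisfy \eqref{layer}, and their total covariance is
\[
\mathsf C_K=a_n^{-1}A^{-d}\big(1-f_K(A)\big),\qquad f_K(\lambda)=\E\min(1,KU/\lambda).
\]
Let $\mathsf C=(a_nP+\Pi)^{-1}$. The operator $a_nP+\Pi-a_nA^d$ has order at most $d-1$. So, for some $C_3\ge1$,
\[
a_n^{-1}A^{-d}(1+C_3A^{-1})^{-1}\le\mathsf C\le a_n^{-1}A^{-d}+C_3A^{-d-1}
\]
as quadratic forms. For large $K$ we have $f_K(\lambda)\ge C_3/(\lambda+C_3)$ for all $\lambda\ge1$. Indeed, $f_K\to1$ uniformly on $[1,2C_3]$ as $K\to\infty$, and $\lambda f_K(\lambda)$ is nondecreasing. Consequently $0\le\mathsf C-\mathsf C_K\le CA^{-d-1}$.

Let $X_0$ be an independent field with covariance $\mathsf C-\mathsf C_K$. The embedding $H^{n+1/2}(M)\subset C^{1/2}(M)$ gives $\E|X_0(x)-X_0(y)|^2\le C|x-y|$.

\section{Proof of Lemma \ref{lem:K}(i)}\label{app:J}

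H\"older estimates of this type are developed in \cite{BBEGZ,BJ}. We derive the form that we need. Write $\omega=\omega_0$, $\|df\|_\psi^2=\int df\wedge d^cf\wedge\omega_\psi^{n-1}$, and
\[
I(\phi,\phi')=\mathsf V^{-1}\int(\phi-\phi')(\omega_{\phi'}^n-\omega_\phi^n).
\]
By \cite[Theorem 1.8 and Lemma 1.9]{BBEGZ}, $I$ satisfies the triangle inequality up to a constant factor, and
\begin{equation}\label{bbegz}
\|d(\phi-\phi')\|^2_\psi\le C\,I(\phi,\phi')^{2^{1-n}}\big(I(\phi,\psi)+I(\phi',\psi)\big)^{1-2^{1-n}} .
\end{equation}

Let $\phi,\phi'$ be the potentials of $\nu,\nu'$. Put $\psi=(\phi+\phi')/3$ and $T=1+\|\nu-\sigma\|+\|\nu'-\sigma\|$. By definition, $I(\phi,\phi')\le2\|\nu-\nu'\|$ and $I(\phi,0)+I(\phi',0)\le T$. The functional $I(\cdot,0)$ is comparable to Aubin's convex functional $J$, so $I(\psi,0)\le CT$. Hence $I\le CT$ on all pairs taken from $\{0,\phi,\phi',\psi\}$.

With $f=\phi-\phi'$, the difference $\cJ(\nu)-\cJ(\nu')$ equals
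\[
\frac1{\mathsf V}\int f\Big(\frac{\bar S}{n+1}\sum_{j=0}^n\omega_\phi^j\wedge\omega_{\phi'}^{n-j}-\Ric(\omega)\wedge\sum_{j=0}^{n-1}\omega_\phi^j\wedge\omega_{\phi'}^{n-1-j}\Big).
\]
Replace the factors $\omega_\phi$ and $\omega_{\phi'}$ by $\omega$, one at a time. Each of $\omega$, $\omega_\phi$, $\omega_{\phi'}$ and $\pm\Ric(\omega)$ is at most $C\omega_\psi$. So, by integration by parts and the Cauchy--Schwarz inequality, each replacement costs at most $C\|df\|_\psi(\|d\phi\|_\psi+\|d\phi'\|_\psi)$. What remains is the integral of $f$ against a fixed smooth form of mass zero. By Poincar\'e's inequality it is at most $C\|df\|_\psi$ in absolute value. Finally, \eqref{bbegz} gives
\[
\|d\phi\|_\psi+\|d\phi'\|_\psi\le CT^{1/2},\qquad \|df\|_\psi\le C\|\nu-\nu'\|^{2^{-n}}T^{1/2-2^{-n}},
\]
and the estimate follows.\qed

\section{Examples: proof of Corollary \ref{cor}}\label{app:ex}

Below, $b=b(x,e^{-t})$.

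\emph{(a)} Approximate a bounded density in $L^2$ by smooth positive densities that are uniformly bounded. The entropies converge, and so do the values of $\cJ$, by Lemma \ref{lem:K}(i). So $\cK$ is bounded below on all the measures $\nu_{\bb,z}$, and Lemma \ref{lem:tree} applies.

\emph{(b)} For $n=1$ we have $\cJ(\nu)=4\pi(\mathbf h-1)\iint\mathsf G\,d\nu\,d\nu+O(1)$, where $\mathsf G$ is the Green function. If $c_1(M)=0$, then $\cJ=O(1)$. In both cases $\cK$ is bounded below, and it is convex up to a bounded error. Moreover $\cK(\sigma_b)$ equals $2\mathbf ht+O(1)$ and $2nt+O(1)$ respectively. This gives the stated thresholds for $Z_1$. Convexity and Lemma \ref{lem:tree} show that every $Z_N$ is finite above them.

\emph{(c)} Suppose $\omega_0\in c_1(M)$. Up to a bounded affine term, $\cJ=-E^*$, where $E^*$ is the pluricomplex energy \cite{Ber,BBEGZ}. This functional is convex, and $E^*(\nu)\le\frac n{n+1}I(\phi,0)$ if $\phi$ is the potential of $\nu$. Hence
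\begin{equation}\label{fano}
\cK(\nu_{\bb,z})\ge\min_i\cK(\sigma_{b_i})-\log N .
\end{equation}

For an automorphism $\Psi$, the cocycle identity gives $\cK(\Psi_*\nu)=\cK(\nu)+\cK(\Psi_*\sigma)$. The surface $M_1$ is toric. In the toric chart at a fixed point $p$, consider the automorphism $y\mapsto e^{-t}y$. By the barycenter formula for the Futaki invariant \cite{Mab}, it changes $\cK$ by $2t(2-\bar m)$. Here $\bar m$ is the mean of the sum of the coordinates on the anticanonical polygon, placed in $\R_+^2$ with the vertex $p$ at the origin. Let $E$ be the exceptional curve.
\begin{itemize}
\item If $p\in E$, the vertices are $(0,0),(1,0),(3,2),(0,2)$. Then $\bar m=9/4$, and the change is $-t/2$.
\item If $p\notin E$, they are $(0,0),(3,0),(1,2),(0,2)$. Then $\bar m=23/12$, and the change is $t/6$.
\end{itemize}

Let $s=\min\big(t,\log_+\frac1{{\rm dist}(x,E)}\big)$. The compact group $U(2)$ acts transitively on $E$, so we may assume that $x$ is within $Ce^{-s}$ of a fixed point $p\in E$. A dilation of ratio $ce^s$ at $p$ turns $\sigma_b$ into a measure that is round at some $(x',e^{s-t})$. Either $s=t$, or $x'$ is at distance at least $c$ from $E$. In the second case, an automorphism from a fixed compact set moves $x'$ to a fixed point outside $E$, and we dilate there by $ce^{t-s}$. In both cases we end with a bounded density. Therefore
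\[
\cK(\sigma_b)=-\frac s2+\frac{t-s}6+O(1).
\]
The points at distance about $e^{-s}$ from $E$ have volume of order $e^{-2s}$. So $Z_1(\beta)$ is comparable to
\[
\sum_{0\le s\le t}e^{(\beta-\kappa-2)s}\,e^{-(\kappa+\beta/3)(t-s)} .
\]
For $\beta\ge0$ this converges exactly when $\beta<\kappa+2$, and it then converges with any polynomial weight. By \eqref{fano} and Lemma \ref{lem:tree}, $\beta_+=\kappa+2$.

\emph{(d)} The K-energy is additive on product measures, so it is unbounded below on $M_1\times M_2$. Tian's $\alpha$-invariant of $M_2$ is at least $5/6$ \cite{Che,CS}. Thus $\int e^{-\frac45(\phi-\sup\phi)}d\sigma\le C$ for all potentials on $M_2$. By Jensen's inequality, on $M_2$,
\[
\Ent(\nu|\sigma)\ge\tfrac45I(\phi,0)-C\ge\tfrac65E^*(\nu)-C,\qquad\text{so}\qquad\cK(\nu)\ge\tfrac16\Ent(\nu|\sigma)-C .
\]
A ball of radius $e^{-t}$ in $M_2$ therefore has K-energy at least $\frac23t-C$. By Lemma \ref{lem:K}, replacing a ball of $M_1\times M_2$ by a product of two balls changes $\cK$ by $o(t)$. Hence $\cK(\sigma_b)\ge-\frac t2+\frac{2t}3-o(t)$ on $M_1\times M_2$, which is bounded below. By \eqref{fano} and Lemma \ref{lem:tree}, $\beta_+=\infty$.\qed

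\begin{thebibliography}{99}\small
\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, \emph{Comm. Pure Appl. Math.} 41 (1988).
\bibitem{BOW} N. Barashkov, J. Oikarinen, M. D. Wong, Small deviations of Gaussian multiplicative chaos and the free energy of the two-dimensional massless Sinh--Gordon model, arXiv:2408.16574.
\bibitem{Bau} R. Bauerschmidt, A simple method for finite range decomposition of quadratic forms and Gaussian fields, \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{BP} N. Berestycki, E. Powell, \emph{Gaussian free field and Liouville quantum gravity}, arXiv:2404.16642.
\bibitem{Ber} R. Berman, A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics, \emph{Adv. Math.} 248 (2013).
\bibitem{BB} R. Berman, B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, \emph{J. Amer. Math. Soc.} 30 (2017).
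\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, \emph{J. Reine Angew. Math.} 751 (2019).
\bibitem{BFK} A. Bilal, F. Ferrari, S. Klevtsov, 2D quantum gravity at one loop with Liouville and Mabuchi actions, \emph{Nuclear Phys. B} 880 (2014).
\bibitem{BV} B. Bonnefont, V. Vargas, The left tail of the subcritical derivative martingale in a branching random walk, arXiv:2312.13811.
\bibitem{BJ} S. Boucksom, M. Jonsson, Measures of finite energy in pluripotential theory: a synthetic approach, arXiv:2307.01697.
\bibitem{Cer} B. Cercl\'e, Liouville conformal field theory on even-dimensional spheres, arXiv:1912.09219.
\bibitem{Che} I. Cheltsov, Log canonical thresholds of del Pezzo surfaces, \emph{Geom. Funct. Anal.} 18 (2008).
\bibitem{CS} I. Cheltsov, C. Shramov, Log canonical thresholds of smooth Fano threefolds, with an appendix by J.-P. Demailly, \emph{Russian Math. Surveys} 63 (2008).
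\bibitem{Chen} X. X. Chen, On the lower bound of the Mabuchi energy and its application, \emph{Int. Math. Res. Not.} (2000).
\bibitem{CHM} X. Chen, Y. Huang, H. Ma, Left tail of the derivative martingale in a Gaussian BRW in the entire subcritical regime, arXiv:2508.11983.
\bibitem{DHKS} L. Dello Schiavo, R. Herry, E. Kopfer, K.-T. Sturm, Conformally invariant random fields, quantum Liouville measures, and random Paneitz operators on Riemannian manifolds of even dimension, arXiv:2105.13925.
\bibitem{DN} T.-C. Dinh, V.-A. Nguy\^en, Characterization of Monge--Amp\`ere measures with H\"older continuous potentials, \emph{J. Funct. Anal.} 266 (2014).
\bibitem{DM} Z. Djadli, A. Malchiodi, Existence of conformal metrics with constant $Q$-curvature, \emph{Ann. of Math.} 168 (2008).
\bibitem{FKZ} F. Ferrari, S. Klevtsov, S. Zelditch, Gravitational actions in two dimensions and the Mabuchi functional, \emph{Nuclear Phys. B} 859 (2012).
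\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS, 2017.
\bibitem{Hiep} P. H. Hiep, H\"older continuity of solutions to the Monge--Amp\`ere equations on compact K\"ahler manifolds, arXiv:0904.4145.
\bibitem{HK} T. Hyt\"onen, A. Kairema, Systems of dyadic cubes in a doubling metric space, \emph{Colloq. Math.} 126 (2012).
\bibitem{Jego} A. Jego, Derivatives of Gaussian multiplicative chaos, arXiv:2601.19614.
\bibitem{JSW} J. Junnila, E. Saksman, C. Webb, Decompositions of log-correlated fields with applications, \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{Lac} H. Lacoin, A universality result for subcritical complex Gaussian multiplicative chaos, \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{LRV} H. Lacoin, R. Rhodes, V. Vargas, Path integral for quantum Mabuchi K-energy, \emph{Duke Math. J.} 171 (2022), 483--545; arXiv:1807.01758.
\bibitem{Mab} T. Mabuchi, Einstein--K\"ahler forms, Futaki invariants and convex geometry on toric Fano varieties, \emph{Osaka J. Math.} 24 (1987).
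\bibitem{RV} R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, \emph{Probab. Surv.} 11 (2014).
\bibitem{Zwo} M. Zworski, \emph{Semiclassical analysis}, AMS, 2012.
\end{thebibliography}

\end{document}
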